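\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\St}{St}

\begin{document}

\title[The Baum--Connes conjecture for Artin groups]{The Baum--Connes conjecture for Artin groups of large and hyperbolic type and length functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Baum--Connes conjecture with coefficients for every Artin group of large type, and for every two-dimensional Artin group whose defining graph has no Euclidean triangle. It follows that these groups satisfy the Kadison--Kaplansky conjecture, and that the $K$-theory of their reduced $C^*$-algebras can be read off the graph. Both proofs are phrased using a length function in the sense of Blufstein. In the large-type case, a constant length function restricts the triangles formed by walls and leads to hierarchies inside the pure Artin group. In the other case, the lengths vary with the labels and give a negatively curved metric that survives a finite sequence of Dehn fillings, the last of which is a hyperbolic group.
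\end{abstract}

\maketitle

\section{Introduction}

Fix a finite set $S$ and a simple graph $\Gamma_S$ on $S$ in which every edge $st$ carries an integer $m_{st}\geq 2$. The \textit{Artin group} $A_S$ is generated by $S$, with one relation
$$\underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}$$
for each edge. Adding the relations $s^2=1$ gives the Coxeter group $W_S$. The kernel $P_S$ of the projection $\pi:A_S\to W_S$ is the \textit{pure Artin group}. A subset $T\subseteq S$ generates a copy of the Artin group $A_T$ of the subgraph that it spans \cite{V}.

The group $A_S$ is of \textit{large type} if all labels are at least $3$. It is \textit{two-dimensional} if the labels $p,q,r$ of every triangle of $\Gamma_S$ satisfy $\frac1p+\frac1q+\frac1r\leq 1$, and a triangle is \textit{Euclidean} if equality holds. The presentation complex of a two-dimensional Artin group is aspherical \cite{CD1,CD2}, so these groups are torsion-free.

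This article is about the operator $K$-theory of such groups. A countable group $G$ satisfies the \textit{Baum--Connes conjecture with coefficients} \cite{BCH} if the assembly map
$$K_*^G(\underline{E}G;B)\longrightarrow K_*(B\rtimes_r G)$$
is an isomorphism for every separable $G$-$C^*$-algebra $B$. We write $\B$ for the class of groups with this property. All the analysis that we need is contained in the following known results.

\begin{thm}\label{permanence}
The class $\B$ has the following properties.
\begin{enumerate}
\item It contains all a-T-menable groups \cite{HK}. Among them are the amenable groups, the Fuchsian groups and the Coxeter groups \cite{BJS}.
\item It contains all word-hyperbolic groups \cite{L}.
\item It is closed under subgroups \cite{CE} and increasing unions \cite{BMP}.
\item If $G$ acts on a tree without inversions and with vertex stabilizers in $\B$, then $G\in\B$ \cite{O1}.
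\item Let $\phi:G\to Q$ be a surjective homomorphism. If $Q\in\B$ and $\phi^{-1}(F)\in\B$ for every finite subgroup $F\leq Q$, then $G\in\B$ \cite{CE,O2}.
\end{enumerate}
\end{thm}

The conjecture is known for braid groups \cite{O2,Sch}. For Artin groups of large type, Ciobanu, Holt and Rees \cite{CHR} combined the rapid decay property with CAT(0) geometry to obtain it, without coefficients, for certain graphs. Haettel \cite{Ha} did the same when all labels are at least $5$. With coefficients, it follows from Theorem \ref{permanence} for the large-type groups with even labels, which are poly-free \cite{BG}, and for the Artin groups that split as graphs of free groups \cite{Sq,J,WY}. More recently, exactness was established for all large-type groups \cite{BCGO} and for the two-dimensional groups whose Coxeter group is hyperbolic \cite{HH}. This gives injectivity of the assembly map. To our knowledge surjectivity has remained open for both families, even without coefficients. Two small examples not covered by the results above are the complete graph on four vertices with all labels $3$, and the triangle with labels $2,3,7$. We settle the conjecture for both families.

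\begin{thm}\label{large}
Every Artin group of large type satisfies the Baum--Connes conjecture with coefficients.
\end{thm}

\begin{thm}\label{hyperbolic}
Let $A_S$ be a two-dimensional Artin group such that $\Gamma_S$ has no Euclidean triangle. Then $A_S$ satisfies the Baum--Connes conjecture with coefficients.
\end{thm}

One step of the large-type case (Lemma \ref{disjoint}) uses an idea that Blufstein \cite{B} introduced to study intersections of parabolic subgroups. He gives each edge of $\Gamma_S$ a length, which may exceed the natural value $1/m_{st}$, in such a way that every triangle has perimeter at most $1$. Curvature is then tested only through the lengths of cycles in links. In Section \ref{lengths} we transfer these length functions to the Davis and Deligne complexes. In Section \ref{pure} we reduce the problem to pure Artin groups of complete graphs.

In Section \ref{walls} we prove Theorem \ref{large}. The constant length function $\frac13$ forces every triangle of walls to be equiangular. This rules out closed dual curves in reduced van Kampen diagrams, and so $P_S$ is a union of groups with finite hierarchies. Hierarchies were used in this way for Haken manifolds in \cite{O1}.

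In Section \ref{fillings} we prove Theorem \ref{hyperbolic}. Here the lengths are not constant, and what matters is that the condition on links passes to suitable quotients. We perform a finite sequence of Dehn fillings and control each kernel by Morse theory in the style of \cite{BB}. Dehn fillings were applied to the Farrell--Jones conjecture in \cite{ACG} and to the Baum--Connes conjecture in \cite{NP}, in both cases for relatively hyperbolic groups. The quotients of two-dimensional Artin groups by powers of the generators were studied by Goldman \cite{Go}.

The two theorems combine as follows.

\begin{cor}\label{combined}
Let $A_S$ be a two-dimensional Artin group. Suppose that no complete subgraph of $\Gamma_S$ with at least four vertices contains both an edge labeled $2$ and a Euclidean triangle. Then $A_S\in\B$. In particular, $C^*_r(A_S)$ has no idempotents other than $0$ and $1$, and
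$$K_0(C_r^*(A_S))\cong\Z^{1+c+e-|S|},\qquad K_1(C_r^*(A_S))\cong\Z^{c},$$
where $e$ is the number of edges of $\Gamma_S$ and $c$ is the number of components left after deleting the edges with even label.
\end{cor}

We do not prove the conjecture for the remaining two-dimensional Artin groups. Remark \ref{limits} explains where each of the two arguments stops.

\section{Length functions}\label{lengths}

In this section we set up the metrics used in both proofs. We assume that $A_S$ is two-dimensional and that $\Gamma_S$ is complete, with at least three vertices. By a \textit{cycle} in a graph we mean an embedded circle.

\begin{definition}\label{length}
A \textit{length function} assigns to each edge $st$ of $\Gamma_S$ a number $l(st)$ with $\frac{1}{m_{st}}\leq l(st)\leq\frac12$, so that every triangle has perimeter at most $1$. It is \textit{strict} if all these perimeters are less than $1$.
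\end{definition}

These are the conditions imposed in \cite{B} on the edges of the Artin complex, except for the triangle inequality, which we will not need. If $A_S$ is of large type, then $l\equiv\frac13$ is a length function. If there are no Euclidean triangles, then $l(st)=1/m_{st}$ is a strict length function.

Let $G$ be $W_S$ or $A_S$. Order the cosets $gG_T$ with $|T|\leq 2$ by inclusion. The geometric realization of this poset is the \textit{Davis complex} $\Sigma$ if $G=W_S$, and the \textit{Deligne complex} $D$ if $G=A_S$. Both are simply connected $2$-complexes \cite{CD1,Da}, and $G$ acts cocompactly. The \textit{type} of the vertex $gG_T$ is $|T|$.

Given a length function, we make each triangle $g\subset g\langle s\rangle\subset gG_{st}$ a Euclidean triangle. It has a right angle at the vertex of type $1$ and angle $\frac{\pi}{2}l(st)$ at the vertex of type $2$, and the side between the vertices of types $0$ and $1$ has length $\varepsilon$. We call this the \textit{Euclidean metric}. Using hyperbolic triangles with the same data, we get the \textit{hyperbolic metric}. For $l(st)=1/m_{st}$, these are the metrics of Moussong and Charney--Davis \cite{CD1}, and essentially that of Martin and Przytycki \cite{MP}. The links of the vertices are the following metric graphs.
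\begin{itemize}
\item At a vertex of type $0$, the link is a subdivision of $\Gamma_S$. In the Euclidean metric the edge $st$ has length $\pi(1-l(st))$.
\item At a vertex of type $1$, it is the complete bipartite graph joining the adjacent vertices of type $0$ to those of type $2$. Its edges have length $\pi/2$.
\item At the vertex $gG_{st}$, it is a subdivision of the graph whose vertices are the cosets of $\langle s\rangle$ and $\langle t\rangle$ in $G_{st}$, with an edge of length $\pi l(st)$ joining $h\langle s\rangle$ to $h\langle t\rangle$ for each $h\in G_{st}$.
\end{itemize}
For $G=W_S$ the last graph is a cycle with $2m_{st}$ edges. For $G=A_S$ we denote it by $L_{st}$. Its cycles have at least $2m_{st}$ edges by \cite[Lemma 6]{AS}.

We call a metric graph \textit{large} if all of its cycles have length at least $2\pi$. In a large graph, open balls of radius $\pi/2$ are convex and contain no cycles.

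\begin{lem}\label{cat}
The complexes $\Sigma$ and $D$ are CAT$(0)$ in the Euclidean metric. If $l$ is strict and $\varepsilon$ is small, they are CAT$(-1)$ in the hyperbolic metric.
\end{lem}

\begin{proof}
By the link condition and the Cartan--Hadamard theorem \cite[II.5]{BH}, we must check that the links are large. This is clear for type $1$, and it follows from $l(st)\geq 1/m_{st}$ for type $2$.

Consider a vertex of type $0$ in the Euclidean metric. A triangle of $\Gamma_S$ gives a cycle of length at least $2\pi$, with strict inequality if $l$ is strict. A longer cycle has at least four edges of length at least $\pi/2$. Two consecutive edges lie in a triangle, so they cannot both have $l=\frac12$. Hence such a cycle is longer than $2\pi$. Finally, the hyperbolic angles tend to the Euclidean ones as $\varepsilon\to0$, so the strict inequalities persist.
\end{proof}

The condition on links is also all that has to be checked in order to take quotients. In the next lemma, $X$ is a simply connected complex made of the hyperbolic triangles above. A group $G$ acts on $X$ by type-preserving simplicial isometries. We assume that vertices of type $0$ have trivial stabilizer, and that $G_y\leq G_x$ whenever $y$ and $x$ are adjacent vertices of types $1$ and $2$.

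\begin{lem}\label{filling}
Suppose that for each vertex $v$ we are given a subgroup $M_v\leq G_v$, so that
\begin{enumerate}
\item $gM_vg^{-1}=M_{gv}$ for all $g\in G$;
\item $M_x\cap G_y=M_y$ whenever $y$ and $x$ are adjacent vertices of types $1$ and $2$;
\item the graph $M_v\backslash\Lk(v)$ is large for every $v$.
\end{enumerate}
Let $M$ be the subgroup generated by all the $M_v$. Then $M\backslash X$ is CAT$(-1)$. The image of $v$ has link $M_v\backslash \Lk(v)$, and its stabilizer in $G/M$ is $G_v/M_v$.
\end{lem}

\begin{proof}
Since $X$ is simply connected, $G$ is the fundamental group of the complex of groups over $G\backslash X$. By (1) and (2), replacing each $G_v$ by $G_v/M_v$ gives a new complex of groups, whose fundamental group is $G/M$. Its local developments have the links in (3), so they have curvature at most $-1$. By \cite[Theorem III.$\mathcal C$.4.17]{BH} it is developable, so its local groups embed in $G/M$. Its simply connected development is $M\backslash X$, which is therefore CAT$(-1)$ with the stated links.
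\end{proof}

\section{The pure Artin group}\label{pure}

In this section we make two reductions. The first one is standard.

\begin{lem}\label{complete}
If $A_T\in\B$ for every $T\subseteq S$ that spans a complete subgraph, then $A_S\in\B$.
\end{lem}

\begin{proof}
If $s$ and $t$ are not adjacent, then $A_S$ is the amalgam of $A_{S\setminus\{s\}}$ and $A_{S\setminus\{t\}}$ over $A_{S\setminus\{s,t\}}$. Apply Theorem \ref{permanence}(4) and induction on $|S|$.
\end{proof}

For an edge $st$ with label $m$, let $\Delta=sts\cdots$ be the alternating product of $m$ letters. Recall that
\begin{equation}\label{product}
P_{st}\cong F_{m-1}\times\langle\Delta^2\rangle,
\end{equation}
where $F_{m-1}$ is free of rank $m-1$, because $P_{st}$ is the fundamental group of the complement of $m$ lines through the origin in $\mathbb C^2$. So $A_{st}$ is a-T-menable, and it belongs to $\B$.

Let $Y$ be the cover of the presentation complex of $A_S$ with fundamental group $P_S$. Its vertex set is $W_S$, and it has an oriented edge from $w$ to $ws$ for all $w\in W_S$ and $s\in S$. Thus $Y^{(1)}$ is the Cayley graph of $W_S$ with every edge doubled. The \textit{reflection} of an edge between $w$ and $ws$ is $wsw^{-1}$.

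We call a coset $wW_{st}$, where $st$ is an edge of $\Gamma_S$, a \textit{polygon}. It spans a cycle with $2m_{st}$ edges in the Cayley graph, and two of these edges have the same reflection exactly when they are opposite. Over each polygon there are $2m_{st}$ cells of $Y$. Each of them has a \textit{source} vertex, and its boundary consists of the two oriented paths from the source to the opposite vertex, the \textit{sink}.

It is not known whether $\B$ is closed under finite extensions, so passing from $P_S$ to $A_S$ needs an argument. We use the retraction of Godelle and Paris \cite{GP}; see also \cite{CP}.

\begin{prop}\label{reduction}
Let $A_S$ be two-dimensional. If $P_S\in\B$, then $A_S\in\B$.
\end{prop}

\begin{proof}
Every finite subgroup of $W_S$ is conjugate into a finite subgroup $W_T$ with $|T|\leq2$ \cite{Da}. By Theorem \ref{permanence}(1), (3) and (5), it is enough to show that $\pi^{-1}(W_T)\in\B$ for such $T$.

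Write each $w\in W_S$ as $p(w)w'$, where $p(w)\in W_T$ and $w'$ is the shortest element of $W_Tw$. The map $p$ is $W_T$-equivariant. It collapses the edges whose reflection is not in $W_T$, and sends every other edge to an edge with the same reflection. We extend it to $Y^{(1)}$ preserving orientations. Either none, one or all of the reflections of a given polygon lie in $W_T$. In the first case the polygon is collapsed to a point. In the second, the two oriented paths bounding a cell are sent to the same oriented edge. In the third, the polygon is $W_T$ itself. Hence $p$ extends to a $W_T$-equivariant retraction of $Y$ onto the corresponding complex $Y_T$ of $A_T$.

Taking quotients by $W_T$ and then fundamental groups, we get a retraction
$$\rho:\pi^{-1}(W_T)\longrightarrow A_T\qquad\text{with}\qquad\pi\circ\rho=\pi .$$
The kernel of $\rho$ lies in $P_S$, so it belongs to $\B$. The group $A_T$ belongs to $\B$ and is torsion-free. Theorem \ref{permanence}(5) now gives $\pi^{-1}(W_T)\in\B$.
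\end{proof}

\section{Walls}\label{walls}

In this section $A_S$ is of large type, and $\Gamma_S$ is complete with at least three vertices. We give $\Sigma$ the Euclidean metric of the length function $l\equiv\frac13$.

A \textit{wall} is the fixed set in $\Sigma$ of a reflection. It is a convex subgraph. Only vertices of type $2$ are fixed by more than one reflection, so two distinct walls meet in at most one point, which is of type $2$. The vertices of type $2$ are the polygons. There are $m_{st}$ walls through the vertex $wW_{st}$, one for each pair of opposite edges of the polygon. They determine $2m_{st}$ points on its link, which is a circle. By our choice of $l$, consecutive points are at distance $\pi/3$, whatever the label.

\begin{lem}\label{disjoint}
Let $H$ be a wall and let $x\notin H$ be a vertex of type $2$. Then some wall through $x$ is disjoint from $H$.
\end{lem}

\begin{proof}
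Otherwise there are three distinct walls $H_1,H_2,H_3$ through $x$ that meet $H$. The intersection points $x_1,x_2,x_3$ are distinct, because two of the $H_i$ meet only at $x$. For $i\neq j$, the sides of the geodesic triangle $xx_ix_j$ lie in the three distinct walls $H_i$, $H$ and $H_j$. Each of its angles is therefore at least $\pi/3$. Since $\Sigma$ is CAT$(0)$, all three are equal to $\pi/3$. So the directions from $x$ to $x_1,x_2,x_3$ are pairwise consecutive among at least six points on a circle, which is impossible.
\end{proof}

An edge of $Y$ is \textit{dual} to the wall of its reflection. The edges dual to a given wall separate $W_S$ into two \textit{half-spaces}. In each cell of $Y$, join the midpoints of opposite edges by an arc, and label the arc with the corresponding wall.

A van Kampen diagram over the standard presentation of $A_S$ maps to $Y$, once we choose the image of one vertex. The arcs in the diagram concatenate into \textit{dual curves}. A dual curve is embedded, since a cell has at most one arc with a given label. It is either closed or ends on the boundary of the diagram.

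\begin{prop}\label{noclosed}
A reduced van Kampen diagram has no closed dual curves.
\end{prop}

\begin{proof}
Suppose that there is one. Choose a closed dual curve $\gamma$ such that the open disk it bounds contains as few whole cells as possible, and let $H$ be its label.

We first show that this disk contains no cell. Suppose that it contains a cell $c$, lying over the polygon $x$. If $x\in H$, let $\gamma'$ be the dual curve through $c$ labeled $H$. If $x\notin H$, use Lemma \ref{disjoint} to choose a dual curve $\gamma'$ through $c$ whose label is disjoint from $H$. In both cases $\gamma'$ does not meet $\gamma$. So $\gamma'$ is closed and encloses fewer cells than $\gamma$, a contradiction.

It follows that the edge path $\beta$ running along the inner side of $\gamma$ lies in a tree. Hence its image is null-homotopic in the graph $Y^{(1)}$. Let $H^-$ be the half-space of $H$ that contains this image. Opposite edges of a cell cross their wall in the same direction. So the edges crossed by $\gamma$ either all point out of $H^-$ or all point into $H^-$. We assume the former; in the other case, exchange sources with sinks and reverse the orientations below.

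Let $\Lambda$ be the graph whose vertices are the edges of $Y$ that are dual to $H$ and point out of $H^-$, and whose edges are the arcs joining them. Slide each arc onto the part of the boundary of its cell that lies in $H^-$. This defines a map $\lambda:\Lambda\to Y^{(1)}$. We claim that $\lambda$ is $\pi_1$-injective on every component.

Let $x\in H$ be a polygon with label $m$. Its vertices in $H^-$ form a path $w_1,\dots,w_m$. The arcs of $\Lambda$ over $x$ form a subgraph $\Lambda_x$ with two vertices and $m$ edges, where the $i$-th edge lies in the cell with source $w_i$. The map $\lambda$ sends this edge to the path from $w_1$ to $w_m$ that runs against the orientations up to $w_i$, and with them afterwards. The $i$-th and $(i+1)$-st paths differ only in which of the two edges between $w_i$ and $w_{i+1}$ they use. Thus $\lambda$ is a homotopy equivalence, relative to the endpoints, from $\Lambda_x$ to the doubled path $w_1,\dots,w_m$.

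Two distinct polygons in $H$ can only share an edge dual to $H$, since the intersection of their stabilizers contains a single reflection. So the doubled paths of distinct polygons have no edge in common. Therefore $\lambda$ is a homotopy equivalence followed by a map of graphs that is injective on edges. This proves the claim.

The curve $\gamma$ maps to a closed path in $\Lambda$, and $\lambda$ sends this path to the image of $\beta$. By the claim the path is null-homotopic in $\Lambda$, so it backtracks. At the backtrack, two cells of the diagram share an edge and map to the same cell of $Y$ as mirror images. Hence the diagram is not reduced.
\end{proof}

A nonempty subset $U\subseteq W_S$ is \textit{convex} if it is an intersection of half-spaces. Let $\widetilde Y$ be the universal cover of $Y$. We denote by $\widetilde Y_U$ the union of the cells of $\widetilde Y$ all of whose vertices project to $U$. It is invariant under $P_S$.

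\begin{cor}\label{simply}
If $U$ is convex, then every component of $\widetilde Y_U$ is simply connected.
\end{cor}

\begin{proof}
Fill an edge loop in $\widetilde Y_U$ with a reduced van Kampen diagram. Consider a half-space containing $U$, with wall $H$. No boundary edge of the diagram is dual to $H$. By Proposition \ref{noclosed} no dual curve is labeled $H$, so the whole diagram projects to that half-space. Since this holds for all such half-spaces, the diagram maps to $\widetilde Y_U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
By Lemma \ref{complete} and \eqref{product}, we may assume that $\Gamma_S$ is complete with at least three vertices. By Proposition \ref{reduction} it suffices to show that $P_S\in\B$.

Let $U$ be finite and convex, and let $C$ be a component of $\widetilde Y_U$. We show by induction on $|U|$ that the stabilizer of $C$ in $P_S$ belongs to $\B$. If $|U|=1$, then $C$ is a point and its stabilizer is trivial. Otherwise some wall $H$ cuts $U$ into two smaller convex sets $U^+$ and $U^-$. The arcs labeled $H$, together with the midpoints of the edges dual to $H$, form a two-sided embedded graph in $C$. Its complementary components correspond to the components of $\widetilde Y_{U^+}$ and $\widetilde Y_{U^-}$ contained in $C$. By Corollary \ref{simply}, the graph dual to this decomposition is a tree. The stabilizer of $C$ acts on it without inversions, and the vertex stabilizers belong to $\B$ by induction. Theorem \ref{permanence}(4) completes the inductive step.

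Only finitely many walls separate two points of a given finite subset of $W_S$, so the intersection of the half-spaces containing that subset is finite. Thus $W_S$ is an increasing union of finite convex sets $U_n\ni1$. Let $C_n$ be the component of $\widetilde Y_{U_n}$ that contains the base vertex. Then $P_S$ is the increasing union of the stabilizers of the $C_n$, and Theorem \ref{permanence}(3) applies.
\end{proof}

\section{Dehn fillings}\label{fillings}

We now turn to Theorem \ref{hyperbolic}. We first give a criterion for lifting the conjecture along a quotient map. Then we construct the quotients for dihedral Artin groups, and finally we assemble them.

In the next proposition, $X$ and $\overline X$ are CAT$(-1)$ complexes made of the hyperbolic triangles of Section \ref{lengths}. Countable groups $G$ and $\overline G$ act on them by type-preserving simplicial isometries. We are given a surjective homomorphism $\phi:G\to\overline G$ and an equivariant simplicial map $q:X\to\overline X$ that is an isometry on each simplex.

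\begin{prop}\label{morse}
Suppose that $\overline G$ and the vertex stabilizers of $G$ belong to $\B$. Suppose also that
\begin{itemize}
\item[$(\ast)$] for each vertex $x\in X$, no cycle of $\Lk(x)$ is mapped into an open ball of radius $\pi/2$ in $\Lk(q(x))$.
\end{itemize}
Then $G\in\B$.
\end{prop}

\begin{proof}
Let $F\leq\overline G$ be finite and put $E=\phi^{-1}(F)$. By Theorem \ref{permanence}(5) it suffices to show that $E\in\B$. The group $F$ fixes a point $o\in\overline X$, so the function $f(x)=d(o,q(x))$ is $E$-invariant. Closed simplices of $\overline X$ are convex. Hence on each closed simplex $\sigma$ of $X$, the function $f$ attains its minimum $h(\sigma)$ at a unique point.

A geodesic of bounded length in $\overline X$ runs through a bounded number of simplices \cite[I.7.28]{BH}, and there are finitely many isometry types of such chains of simplices starting at $o$. So $h$ takes only finitely many values below any bound. List its values as $r_0<r_1<\cdots$. Let $X_n$ be the subcomplex of the barycentric subdivision of $X$ spanned by the simplices $\sigma$ with $h(\sigma)\leq r_n$, and put $X_{-1}=\emptyset$.

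Call a point $x$ \textit{critical at level $n$} if $f(x)=r_n$ and $x$ is the minimum point of the smallest simplex containing it. Let $\St(x)\subseteq X_n$ be the subcomplex spanned by the simplices that contain $x$. It is a cone. Consider a chain $\sigma_0\subset\dots\subset\sigma_k$ that lies in $X_n$ but not in $X_{n-1}$. Then $h(\sigma_0)=r_n$, so the chain lies in $\St(x)$ for exactly one point $x$ critical at level $n$, namely the minimum point of $\sigma_0$. Thus $X_n$ is obtained from $X_{n-1}$ by attaching the cones $\St(x)$ along the subcomplexes
$$\St^{\downarrow}(x)=\St(x)\cap X_{n-1}.$$

We claim that every component of $\St^\downarrow(x)$ is a tree. If $x$ is not a vertex, then $\St^\downarrow(x)$ is a discrete set of barycenters of triangles. If $q(x)=o$, it is empty. In the remaining case $x$ is a vertex, and $\St^\downarrow(x)$ is a subgraph of the barycentric subdivision of $\Lk(x)$. By convexity and the first variation formula \cite[II.3.6]{BH}, an edge at $x$ belongs to it exactly when its image makes an angle less than $\pi/2$ with the geodesic to $o$. A cycle in $\St^\downarrow(x)$ would therefore give a cycle of $\Lk(x)$ whose vertices map into an open ball of radius $\pi/2$. This ball is convex, so the whole cycle would map into it, contrary to $(\ast)$.

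Let $C$ be a component of $X_n$. Form a bipartite graph $\mathcal G_C$ with a vertex for each component of $X_{n-1}$ in $C$, a vertex for each cone $\St(x)$ in $C$, and an edge for each component of each $\St^\downarrow(x)$. By the claim and van Kampen's theorem, $\pi_1(C)$ is the free product of $\pi_1(\mathcal G_C)$ and the fundamental groups of those components of $X_{n-1}$. In particular, each inclusion $X_{n-1}\subseteq X_n$ is $\pi_1$-injective on components. The union of the $X_n$ is simply connected, so all their components are simply connected. Hence $\mathcal G_C$ is a tree.

The stabilizer of $C$ in $E$ acts on $\mathcal G_C$ without inversions. Each vertex stabilizer either stabilizes a component of $X_{n-1}$ or fixes a point of $X$, and in the latter case it fixes a vertex of $X$. By induction and Theorem \ref{permanence}(4), the stabilizers of the components of all the $X_n$ belong to $\B$. Finally, $E$ is the increasing union of the stabilizers of the components containing a given vertex.
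\end{proof}

Let $st$ be an edge with label $m$, and let $\R$ be a set of reflections of $W_{st}$. Let $M_\R$ be the subgroup generated by the elements
$$gu^8g^{-1},\qquad g\in A_{st},\quad u\in\{s,t\},\quad \pi(gug^{-1})\in\R.$$
It is a normal subgroup of $P_{st}$. Put $L_\R=M_\R\backslash L_{st}$. In the next lemma, distances are measured by giving each edge length $1$. When $\R$ contains all the reflections, the description of the quotient group and the bound on cycles are due to Goldman \cite{Go}.

\begin{lem}\label{dihedral}
Suppose that $m\geq3$.
\begin{enumerate}
\item For $g\in A_{st}$ and $u\in\{s,t\}$, the group $M_\R\cap\langle gug^{-1}\rangle$ equals $\langle gu^8g^{-1}\rangle$ if $\pi(gug^{-1})\in\R$, and is trivial otherwise.
\item The group $P_{st}/M_\R$ belongs to $\B$. If $\R$ contains all the reflections, it is residually finite.
\item Every cycle of $L_\R$ has at least $2m$ edges.
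\item If $\R\subseteq\R'$, then no cycle of $L_\R$ is mapped into an open ball of radius $m/2$ in $L_{\R'}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $L=L_{st}$. Conjugation by $\Delta$ preserves $\{s,t\}$. So right multiplication by $\Delta$ is an automorphism $\delta$ of $L$, which generates a free action of $\Z$ commuting with $A_{st}$. For each $g$, the edges $g,gs,gst,\dots$ lie on a line that $\delta$ translates by $m$ edges, and so do the edges $g,gt,gts,\dots$. These lines project to oriented cycles with $m$ edges in $L/\langle\delta\rangle$. Attach an oriented $m$-gon, called a \textit{tile}, to each such cycle, and call the resulting complex $\T$. Each edge lies in two tiles, which induce opposite orientations on it.

The group $P_{st}/\langle\Delta^2\rangle$ acts freely on the complement of the vertices of $\T$. The quotient of $\T$ is a sphere made of two tiles, whose $m$ vertices correspond to the reflections of $W_{st}$. The loops around them correspond to the elements $gu^2g^{-1}$. By \eqref{product}, the deck group is free of the same rank as the fundamental group of the punctured sphere. Since free groups of finite rank are Hopfian, the covering is universal.

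It follows that $P_{st}/M_\R\langle\Delta^2\rangle$ is the fundamental group of the sphere with cone points of order $4$ at $\R$ and punctures at the other vertices. This is a Fuchsian group, in which $gu^2g^{-1}$ has order $4$ or infinite order accordingly. This proves (1). The first part of (2) follows from Theorem \ref{permanence}(1) and (5), because $P_{st}/M_\R$ is a central extension of this Fuchsian group by a cyclic group.

Moreover, $\T_\R=M_\R\backslash\T$ is a tessellation of the hyperbolic plane by $m$-gons. Each vertex either has degree $8$ or is ideal. A closed edge path in $\T_\R$ bounds a unique $2$-chain, and we define its \textit{area} as the sum of the coefficients. Area is preserved by the maps $\T_\R\to\T_{\R'}$. We need two facts about a cycle $\alpha$ in $\T_\R$.
\begin{itemize}
\item[(a)] The area of $\alpha$ is not zero. Indeed, up to sign it is the number of tiles that $\alpha$ encloses.
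\item[(b)] The cycle $\alpha$ has at least $m$ edges. To see this, make the tiles regular Euclidean polygons with sides of length $1$. Then $\T_\R$ is CAT$(0)$. The nearest-point projection to a tile enclosed by $\alpha$ does not increase lengths, and maps $\alpha$ onto the boundary of that tile with degree $\pm1$.
\end{itemize}

Let $L'\to\T_\R^{(1)}$ be the $\Z$-cover defined by area. We claim that $L'=L_\R$. The covering $L\to\T^{(1)}$ has holonomy $\delta$ around every tile, so it is also defined by area. Hence $\T^{(1)}\to\T^{(1)}_\R$ lifts to a $\Z$-equivariant map $\psi:L\to L'$. Each of the given generators $a$ of $M_\R$ fixes a vertex of $L$. So $\psi$ and $\psi\circ a$ are lifts of the same map that agree at a point, and they are equal. Thus $\psi$ induces a $\Z$-equivariant map $L_\R\to L'$ over $\T^{(1)}_\R$. The fibers of $L_\R$ are $\Z$-orbits and those of $L'$ are free $\Z$-orbits, so this map is an isomorphism.

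In particular, $\Delta^2$ has infinite order in $P_{st}/M_\R$. If $\R$ contains all the reflections, then a subgroup of finite index in $P_{st}/M_\R$ is the fundamental group of a circle bundle over a closed surface. Such groups are residually finite \cite{He}, and this completes (2).

A cycle of $L_\R$ projects to a closed path in $\T_\R$ without backtracking and with area zero. By (a) this path passes twice through some vertex. So it splits into two closed paths, each of which contains a cycle. Now (b) gives (3).

For (4), suppose that a cycle of $L_\R$ maps into such a ball. Its projection to $\T_\R$ contains a cycle $\alpha$, and $\alpha$ maps into an open ball of radius $m/2$ in $\T^{(1)}_{\R'}$. By (b) this ball contains no cycle. Hence $\alpha$ has area zero, contradicting (a).
\end{proof}

If $m=2$, then $A_{st}=\Z^2$ and $L_\R$ is a complete bipartite graph, so (1), (2) and (3) still hold. Item (4) fails when $\R$ is empty and $\R'$ contains both reflections. For this reason we will not kill all the eighth powers at once.

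\begin{proof}[Proof of Theorem \ref{hyperbolic}]
As before, we may assume that $\Gamma_S$ is complete with at least three vertices, and it suffices to show that $P_S\in\B$. Give $D$ the CAT$(-1)$ metric of the strict length function $l(st)=1/m_{st}$.

Choose a torsion-free normal subgroup of finite index in $W_S$, which exists by Selberg's lemma. The \textit{color} of a reflection is its image in the finite quotient. Number the colors $1,\dots,k$. The product of two distinct commuting reflections has order $2$, so their colors are different.

Fix $0\leq j\leq k$. For a vertex $y=g\langle s\rangle$ of $D$, put $M_y=\langle gs^8g^{-1}\rangle$ if the color of $\pi(gsg^{-1})$ is at most $j$, and $M_y=1$ otherwise. For a vertex $x$ of type $2$, let $M_x$ be generated by the groups $M_y$ with $y$ adjacent to $x$. It is conjugate to one of the groups $M_\R$. For vertices of type $0$ take the trivial group.

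These groups satisfy the hypotheses of Lemma \ref{filling} for the action of $P_S$ on $D$. Indeed, the quotient links of type $1$ are still complete bipartite graphs, and the other conditions follow from items (1) and (3) of Lemma \ref{dihedral}, which also hold for $m=2$. We obtain quotients
$$P_S=P_0\to P_1\to\dots\to P_k$$
acting on CAT$(-1)$ complexes $D=D_0\to D_1\to\dots\to D_k$. All vertex stabilizers belong to $\B$, since they are cyclic or of the form $P_{st}/M_\R$.

We check that each map $D_j\to D_{j+1}$ satisfies $(\ast)$. At a vertex of type $0$ it is an isomorphism of large links. At a vertex of type $2$ with label $m\geq3$, the edges of $L_\R$ have length $\pi/m$, so $(\ast)$ is Lemma \ref{dihedral}(4).

At a vertex of type $1$, or of type $2$ with label $2$, both links are complete bipartite graphs with edges of length $\pi/2$. We claim that the map is injective on one side of the bipartition. For type $1$, it is injective on the vertices of type $2$. For label $2$, at most one of the two reflections has color $j+1$, and a power of $s$ fixes every coset of $\langle s\rangle$ in $\Z^2$. So in both cases a cycle contains two vertices whose images are at distance $\pi$, and $(\ast)$ holds. By Proposition \ref{morse}, it is now enough to show that $P_k\in\B$.

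For $j=k$ the family $M_v$ is equivariant under all of $A_S$. So Lemma \ref{filling} also describes the action on $D_k$ of the group
$$G=A_S/\langle\langle s^8: s\in S\rangle\rangle,$$
which contains $P_k$. The stabilizers of vertices of type $1$ have order $8$. The stabilizer $G_x$ of a vertex of type $2$ is residually finite by Lemma \ref{dihedral}(2), and it acts properly and cocompactly on the locally finite graph $\Lk(x)$. Hence it has a normal subgroup $N_x$ of finite index whose nontrivial elements move every point of $\Lk(x)$ by at least $2\pi$. Choose these subgroups equivariantly, and take the trivial group at all other vertices. Each $N_x$ acts freely on $\Lk(x)$ with large quotient, so Lemma \ref{filling} applies once more.

We obtain a quotient $\overline G$ of $G$ acting on a CAT$(-1)$ complex $\overline D$, cocompactly and with finite stabilizers. Thus $\overline G$ is word-hyperbolic. By Theorem \ref{permanence}(2) and (3), the image of $P_k$ in $\overline G$ belongs to $\B$. The map $D_k\to\overline D$ induces coverings on links. It therefore sends cycles to closed paths without backtracking, and it satisfies $(\ast)$. Proposition \ref{morse} gives $P_k\in\B$, as required.
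\end{proof}

\begin{proof}[Proof of Corollary \ref{combined}]
By Lemma \ref{complete} we may assume, for the first assertion, that $\Gamma_S$ is complete. Then either Theorem \ref{large} applies, or Theorem \ref{hyperbolic} applies, or $\Gamma_S$ is a single Euclidean triangle. In the last case $A_S$ is an amalgam or an HNN extension of free groups by \cite{Sq}, so it belongs to $\B$ by Theorem \ref{permanence}(1) and (4).

For a torsion-free group, surjectivity of the assembly map implies that there are no nontrivial idempotents \cite{BCH}. The assembly map also identifies $K_*(C_r^*(A_S))$ with the $K$-homology of the presentation complex. That complex has dimension at most $2$, so $K_0\cong\Z\oplus H_2(A_S)$ and $K_1\cong H_1(A_S)\cong\Z^c$. The group $H_2(A_S)$ is free abelian, and its rank is $c+e-|S|$ because the Euler characteristic is $1-|S|+e$.
\end{proof}

\begin{remark}\label{limits}
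If $m_{st}=2$ and $r$ is a third generator adjacent to both $s$ and $t$, then both walls through the vertex $W_{st}$ meet the wall of $r$. So Lemma \ref{disjoint} fails. If $\Gamma_S$ has a Euclidean triangle, then there is no strict length function, and the last step of the proof of Theorem \ref{hyperbolic} no longer produces a CAT$(-1)$ complex. The groups left out of Corollary \ref{combined} are those in which both problems occur in a complete subgraph with at least four vertices.
\end{remark}

\begin{thebibliography}{BCGO}

\bibitem[ACG]{ACG} Y. Antol\'in, R. Coulon and G. Gandini, \textit{Farrell--Jones via Dehn fillings}, J. Topol. Anal. 10 (2018).

\bibitem[AS]{AS} K. Appel and P. Schupp, \textit{Artin groups and infinite Coxeter groups}, Invent. Math. 72 (1983).

\bibitem[BCH]{BCH} P. Baum, A. Connes and N. Higson, \textit{Classifying space for proper actions and $K$-theory of group $C^*$-algebras}, Contemp. Math. 167 (1994).

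\bibitem[BMP]{BMP} P. Baum, S. Millington and R. Plymen, \textit{Local-global principle for the Baum--Connes conjecture with coefficients}, $K$-Theory 28 (2003).

\bibitem[BB]{BB} M. Bestvina and N. Brady, \textit{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem[BG]{BG} R. Blasco-Garc\'ia, \textit{Poly-freeness of large even Artin groups}, arXiv:2009.08747.

\bibitem[B]{B} M. A. Blufstein, \textit{Parabolic subgroups of two-dimensional Artin groups and systolic-by-function complexes}, Bull. Lond. Math. Soc. 54 (2022).

\bibitem[BCGO]{BCGO} M. Blufstein, V. Chepoi, H. Gui and D. Osajda, \textit{Fit systolic groups, exactly}, arXiv:2602.16472.

\bibitem[BJS]{BJS} M. Bo\.zejko, T. Januszkiewicz and R. Spatzier, \textit{Infinite Coxeter groups do not have Kazhdan's property}, J. Operator Theory 19 (1988).

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.

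\bibitem[CE]{CE} J. Chabert and S. Echterhoff, \textit{Permanence properties of the Baum--Connes conjecture}, Doc. Math. 6 (2001).

\bibitem[CD1]{CD1} R. Charney and M. Davis, \textit{The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups}, J. Amer. Math. Soc. 8 (1995).

\bibitem[CD2]{CD2} R. Charney and M. Davis, \textit{Finite $K(\pi,1)$s for Artin groups}, in Prospects in topology, Ann. of Math. Stud. 138, 1995.

\bibitem[CP]{CP} R. Charney and L. Paris, \textit{Convexity of parabolic subgroups in Artin groups}, Bull. Lond. Math. Soc. 46 (2014).

\bibitem[CHR]{CHR} L. Ciobanu, D. Holt and S. Rees, \textit{Rapid decay and Baum--Connes for large type Artin groups}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[Da]{Da} M. Davis, \textit{The geometry and topology of Coxeter groups}, Princeton Univ. Press, 2008.

\bibitem[GP]{GP} E. Godelle and L. Paris, \textit{$K(\pi,1)$ and word problems for infinite type Artin--Tits groups, and applications to virtual braid groups}, Math. Z. 272 (2012).

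\bibitem[Go]{Go} K. Goldman, \textit{2-dimensional Shephard groups}, preprint, 2024.

\bibitem[Ha]{Ha} T. Haettel, \textit{XXL type Artin groups are CAT(0) and acylindrically hyperbolic}, Ann. Inst. Fourier 72 (2022).

\bibitem[He]{He} J. Hempel, \textit{Residual finiteness for $3$-manifolds}, in Combinatorial group theory and topology, Ann. of Math. Stud. 111, 1987.

\bibitem[HK]{HK} N. Higson and G. Kasparov, \textit{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).

\bibitem[HH]{HH} C. Horbez and J. Huang, \textit{Boundary amenability and measure equivalence rigidity among two-dimensional Artin groups of hyperbolic type}, preprint, 2020.

\bibitem[J]{J} K. Jankiewicz, \textit{Residual finiteness of certain 2-dimensional Artin groups}, Adv. Math. 405 (2022).

\bibitem[L]{L} V. Lafforgue, \textit{La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. 6 (2012).

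\bibitem[MP]{MP} A. Martin and P. Przytycki, \textit{Acylindrical actions for two-dimensional Artin groups of hyperbolic type}, Int. Math. Res. Not. (2022).

\bibitem[NP]{NP} S. Nishikawa and N. Petrosyan, \textit{Dehn fillings, equivariant homology, and the Baum--Connes conjecture}, preprint, 2025.

\bibitem[O1]{O1} H. Oyono-Oyono, \textit{Baum--Connes conjecture and group actions on trees}, $K$-Theory 24 (2001).

\bibitem[O2]{O2} H. Oyono-Oyono, \textit{Baum--Connes conjecture and extensions}, J. Reine Angew. Math. 532 (2001).

\bibitem[Sch]{Sch} T. Schick, \textit{Finite group extensions and the Baum--Connes conjecture}, Geom. Topol. 11 (2007).

\bibitem[Sq]{Sq} C. Squier, \textit{On certain $3$-generator Artin groups}, Trans. Amer. Math. Soc. 302 (1987).

\bibitem[V]{V} H. van der Lek, \textit{The homotopy type of complex hyperplane complements}, Ph.D. thesis, Nijmegen, 1983.

\bibitem[WY]{WY} X. Wu and S. Ye, \textit{Splittings and poly-freeness of triangle Artin groups}, preprint, 2023.

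\end{thebibliography}

\end{document}
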